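\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\cc}{\mathfrak c}
\newcommand{\ee}{\mathfrak e}
\newcommand{\LL}{\mathsf L}
\newcommand{\nn}{\mathsf n}
\newcommand{\bH}{\mathbf H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}
\newcommand{\C}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Extended states on supercritical percolation clusters}
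\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplacian on the infinite cluster of Bernoulli bond percolation on $\Z^d$, $d\ge3$, has absolutely continuous spectrum in an interval $[0,E_0]$, for every parameter above the percolation threshold. Quantitative homogenization shows that the cluster acts on long waves as a weakly random medium. We attach absorbing probes to this medium and study the electrical network formed by the fluxes between them. The main step shows that this network is additive, up to a small error and with exponentially high probability. A bootstrap on the length scale then bounds the conductance between two probes from below, uniformly in their distance.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary of main results}
Consider Bernoulli bond percolation on $\Z^d$ with parameter $\pp>\pp_c$. Let $\C_\infty$ be the infinite cluster and let
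\[
Hu(x):=\sum_{y\,:\,\{x,y\}\text{ open}}\big(u(x)-u(y)\big).
\]
This is the operator $-\nabla\cdot\mathbf a\nabla$ with independent coefficients in $\{0,1\}$. Homogenization describes its harmonic functions, and it describes waves of small frequency up to a finite time. It does not say whether such waves escape to infinity or are eventually trapped by the disorder. We show that, in three or more dimensions, waves of almost every small frequency can escape.

\begin{theorem}[Extended states]\label{t.main}
Let $d\ge3$ and $\pp\in(\pp_c,1)$. There exists $E_0(d,\pp)>0$ such that, almost surely, for Lebesgue almost every $E\in(0,E_0)$ there is $x\in\C_\infty$ with
\[
\lim_{\eta\downarrow0}\Im\,(H-E-i\eta)^{-1}(x,x)>0 .
\]
In particular, the absolutely continuous spectrum of $H$ on $\ell^2(\C_\infty)$ almost surely contains $[0,E_0]$.
\end{theorem}

For $\pp<\pp_c$ the spectrum is pure point. Hence the threshold for absolutely continuous spectrum of the Laplacian equals $\pp_c$. The spectrum in $[0,E_0]$ is not purely absolutely continuous: pairs of equal dangling paths carry finitely supported eigenfunctions, whose eigenvalues are dense in this interval (compare~\cite{CCFST}). We make no claim about singular continuous spectrum, the rate of transport, or the adjacency operator.

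The point of view is that of Armstrong, Kuusi and Mourrat~\cite{AKM}: one looks for an energy which is almost additive across scales, and deduces properties of solutions from it. At positive frequency there is no variational energy. We use instead the Dirichlet form built from the fluxes between weak absorbers, called probes. Additivity means that removing some probes has almost the same effect as minimizing this form over their potentials (Proposition~\ref{p.add}).

The proof of additivity takes place in cells only logarithmically larger than the mean free path. It is valid whatever the medium outside the cell. The error it leaves is small but does not decay with the scale. The bootstrap tolerates such an error precisely when $d>2$.

\subsection{Background and comparison to previous works}
The spectral theory of percolation clusters goes back to de Gennes, Lafore and Millot~\cite{dGLM}. On $\Z^d$, the rigorous results mostly concern the density of states; see~\cite{CCFST,MS,BSV}. On trees, absolutely continuous spectrum is known for weak randomness~\cite{AB}, while for the adjacency operator it is absent just above $\pp_c$~\cite{BO}. For uniformly elliptic random operators, Benoit and Gloria~\cite{BG} and Duerinckx and Gloria~\cite{DG} used homogenization to obtain transport up to large finite scales and lower bounds on localization lengths.

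The closest result is the recent preprint of OpenAI~\cite{OAI}. It proves purely absolutely continuous spectrum in an interval for the Anderson model on $\Z^d$, $d\ge3$, with a weak, uniformly distributed potential. See also~\cite{YY} for finite volumes. In Theorem~\ref{t.main} the disorder is not weak, the operator is degenerate, the interval reaches the bottom of the spectrum, and the law has no density. Like~\cite{OAI}, we read squared resolvent entries as conductances. We use none of its results, and our induction is different.

Several tools are borrowed.
\begin{itemize}
\item The regularity theory on the cluster is due to Armstrong and Dario~\cite{AD}, and builds on~\cite{Ba,AKM}.
\item The coarse-grained operator is a block-spin transformation, as in~\cite{GK,MP}.
\item Floating probes were introduced by B\"uttiker~\cite{Bu}.
\item Self-consistent equations were combined with restriction estimates and matrix concentration by Black, Drogin and Hern\'andez~\cite{BDH}.
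\item Monotonicity arguments replace the Wegner estimate for Bernoulli variables in~\cite{BK,DS}. Those works rely on unique continuation, which fails on a cluster. Section~\ref{s.res} gives a substitute.
\item An induction on effective conductances appears in~\cite{DSZ} for a supersymmetric model.
\end{itemize}

\subsection{Outline of the paper}
Section~\ref{s.not} defines the networks. Section~\ref{s.boot} states additivity and deduces Theorem~\ref{t.main} from it. Sections~\ref{s.cg}, \ref{s.res} and~\ref{s.free} treat the coarse-grained operator, the resonances and the averaged medium. They are combined in Section~\ref{s.cell} to analyze one cell. Additivity is proved in Section~\ref{s.add}.

\section{Assumptions and notation}\label{s.not}

\subsection{Scales}
Fix $d\ge3$, $\pp\in(\pp_c,1)$ and a small constant $\kappa(d,\pp)>0$. Given a small $E>0$, let $r$ be the largest multiple of $8$ with $r^2E\le\kappa^2$. Set
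\[
\bH:=r^2(H-E),\quad \lambda:=r^{-d/2},\quad \ell:=\lambda^{-2},\quad k:=\ell^{d-1},\quad \LL:=\log r,\quad\rho:=\lceil\LL^4\rceil .
\]
We tile $\Z^d$ by \emph{blocks} $\square_z:=rz+\{0,\dots,r-1\}^d$ and call $z$ a \emph{site}. The \emph{core} of a block is the concentric cube of half its side. Distances are counted in blocks unless they are called microscopic. Two sites are \emph{nearby} if their distance is at most $100\rho$. In these units the wavelength is of order one, the disorder has size $\lambda$, and the mean free path is about $\ell$.

For deterministic quantities, $X\prec Y$ means $|X|\le\LL^CY$. For random ones it means that for every $m$ there is $C$ such that $\P[|X|>\LL^CY]\le e^{-\LL^m}$. We write $\mathrm{poly}$ for a quantity bounded by $r^C$. A quantity is \emph{negligible} if it is at most $\mathrm{poly}\cdot e^{-\LL^3}$. We set $\theta:=\exp(-\LL^{5/2})$ and always assume $0<\eta\le e^{-\LL^3}$. All estimates are uniform in $\eta$.

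\subsection{Probes and networks}
A vertex $x\in4\Z^d$ in the core of a block is an \emph{anchor} if two conditions hold. First, all edges at $x+e_1$ other than $\{x,x+e_1\}$ are closed. Second, $x$ is joined inside the microscopic ball $B_r(x)$ to a point of $4\Z^d$ at distance at least $r/2$. The edge $\{x,x+e_1\}$ is the \emph{leaf} of $x$. Given all other edges, the anchors are known and their leaves are independent Bernoulli variables. Define
\[
Qu(z):=\lambda\sum_{\text{anchors }x\in\square_z}u(x).
\]

An \emph{absorber} is a nonnegative operator $\Gamma$. The resolvent $\bG=(\bH-i\Gamma)^{-1}$ satisfies the Ward identity
\begin{equation}\label{e.ward}
\Im\bG=\bG\Gamma\bG^*=\bG^*\Gamma\bG .
\end{equation}
We call $\Gamma$ \emph{admissible} if $\Gamma=\eta+Q^*\Gamma_cQ+\Gamma_s$, where $\Gamma_c$ and $\Gamma_s$ are deterministic and diagonal, $0\le\Gamma_c\le1$ and $0\le\Gamma_s\le\theta$. We identify $\Gamma_c$ with $Q^*\Gamma_cQ$.

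For $y\in\Z^d$, the \emph{probe} $P_y$ is the function on sites
\[
P_y(z):=\gamma\lambda^2\ell^{-1}\dist\big(z,\ \Z^d\setminus(\ell y+\{0,\dots,\ell-1\}^d)\big).
\]
Here $\gamma$ is a negative power of $\LL$, fixed in Proposition~\ref{p.eq}. For finite $A\subset\Z^d$ let $P_A:=\sum_{y\in A}P_y$ and
\[
N:=P_A^{1/2}\,Q(\bH-i\eta-iQ^*P_AQ)^{-1}Q^*\,P_A^{1/2}.
\]
The matrix $N$ is complex symmetric, and $\Im N\ge NN^*$, so $\|N\|\le1$. Let $\cc:=\nu\Tr P_0$, where $\nu$ is a constant of order one defined in Section~\ref{s.free}. Thus $\cc\asymp\gamma k$. We let $u,v\in[0,1]^A$ act as constants on each probe, and set
\begin{align*}
b_A(u,v)&:=\cc^{-1}\big(\Tr(uv\Im N)-\Tr(vNuN^*)\big)\\
&=\tfrac12\sum_{x,y}c_{xy}(u_x-u_y)(v_x-v_y)+\sum_xc_xu_xv_x .
\end{align*}
Here $c_{xy}=\|N_{xy}\|_{\rm HS}^2/\cc$, and $c_x\ge0$. So $b_A$ is the Dirichlet form of a network with a ground at potential zero. Its energy and currents are
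\[
\En_A(u):=b_A(u,u),\qquad J_x(u):=b_A(u,\mathbf 1_x).
\]
A change of $N$ changes $b_A(u,v)$ by at most $3/\cc$ times its trace norm.

For a resolvent $\bG$ and a finite-rank absorber $Z$, put $\bG_Z:=(\bG^{-1}-iZ)^{-1}$ and
\[
\nn(Z):=\Tr(Z\Im\bG_Z).
\]
This quantity counts the resonances seen by $Z$.

\begin{lemma}\label{l.abs}
\emph{(i)} $\nn(Z)$ is nondecreasing in $Z$.
\emph{(ii)} Adding $Z$ changes $N$ by at most $10\nn(Z)$ in trace norm.
\emph{(iii)} For admissible absorbers, flipping one edge changes $\nn(Z)$, and $N$ in trace norm, by at most $C$.
\end{lemma}
\begin{proof}
The derivative of $\nn$ in a direction $Z'\ge0$ is $\Tr Z'(\Im\bG_Z+\operatorname{Re}\bG_ZZ\bG_Z)$. It is nonnegative by~\eqref{e.ward} and Cauchy--Schwarz.

For (ii), let $F:=Z^{1/2}\bG_ZZ^{1/2}$. Then $\bG-\bG_Z=-i\bG_ZZ^{1/2}(1+iF)^{-1}Z^{1/2}\bG_Z$. By~\eqref{e.ward}, both $F$ and $Z^{1/2}\bG_ZQ^*P_A^{1/2}$ have squared Hilbert--Schmidt norm at most $\nn$. So $F$ is the sum of a matrix of norm at most $\frac12$ and one of rank at most $4\nn$. The change in $N$ is therefore a matrix of trace norm at most $2\nn$ plus one of rank at most $4\nn$. It also has norm at most $2$, and (ii) follows.

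For (iii), a flip changes $\bH$ and $Q$ by bounded rank, and $N$ and $F$ are contractions.
\end{proof}

\section{The bootstrap outline}\label{s.boot}

A \emph{matching} is a finite family of disjoint pairs in $\Z^d$. An \emph{orientation} of it is a splitting $S\cup S'$ of its points which separates every pair. The rest of the paper after this section proves the following statement.

\begin{proposition}\label{p.add}
Let $\ep>0$ and $a\ge1$. The following hold if $E$ is small enough.
\begin{enumerate}
\item[(i)] \emph{Additivity.} Let $A'\subset A$ be finite. With probability at least $1-e^{-a|A|}$, for all $u\in[0,1]^{A'}$,
\[
\Big|\En_{A'}(u)-\min\big\{\En_A(\tilde u):\tilde u\in[0,1]^A,\ \tilde u|_{A'}=u\big\}\Big|\le\ep|A| .
\]
\item[(ii)] \emph{Base case.} For every oriented matching of nearest neighbors,
\[
\P\big[\En_{S\cup S'}(\mathbf 1_S)<|S|/4\big]\le e^{-a|S|}.
\]
\end{enumerate}
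\end{proposition}

Call a matching \emph{$R$-good} if every orientation of every submatching satisfies
\[
\P\big[\En_{S\cup S'}(\mathbf 1_S)<|S|/R\big]\le e^{-a|S|/R}.
\]
A \emph{bundle} $(S,v)$ is the family of pairs $\{x,x+v\}$, $x\in S$. It is a union of two matchings. It is $R$-good if every matching contained in it is $R$-good. Nearest-neighbor bundles are $4$-good.

\begin{lemma}[Routing]\label{l.route}
Suppose each pair of a matching is joined by $n$ paths. Suppose the steps of all these paths are assigned to bundles, with no pair of a bundle used twice. Let bundle $i$ be $R_i$-good and carry a weight $h_i\ge1$, with $\sum1/h\le2$ along every path. Then the matching is $R$-good whenever
\[
R\ge\max\Big\{1,\ \frac{64}n\sum_ih_iR_i\Big\}.
\]
This holds provided $\ep$ and $1/a$ are small in terms of $R$, $n$, the number of bundles and the number of steps per path.
\end{lemma}
\begin{proof}
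Fix an oriented submatching with $s$ pairs, and let $A$ be the set of vertices of its paths. Then $2s\le|A|\le Cs$. Put $e_0:=4s/R$. Outside an event of probability $C^{|A|}(e^{-ae_0}+e^{-a|A|})\le e^{-as/R}$, two things hold. Additivity holds for all $A'\subset A$. Moreover, every oriented matching in bundle $i$, within $A$, with $s'\ge R_ie_0$ pairs has energy at least $s'/R_i$.

Let $u$ be the minimizing extension of $\mathbf 1_S$ to $A$. Put $\delta:=1/(4h_i)$ and $u_t:=\min\{1,(u-t)_+/\delta\}$. In a matching of bundle $i$, consider the pairs on which $u_t$ takes both values $0$ and $1$. Their number is at most $R_i(e_0+\En_A(u_t)+\ep|A|)$. Since $\int_0^1\En_A(u_t)\,dt\le\En_A(u)/\delta$, integration in $t$ gives
\[
\sum_{\text{pairs}}(|u_x-u_y|-\delta)_+\le R_i\big(4h_i\En_A(u)+e_0+\ep|A|\big).
\]
Every path contributes at least $\frac12$ to the sum of the left sides. Therefore $4\En_A(u)+e_0+\ep|A|\ge16s/R$. If $\ep|A|\le s/R$, additivity yields $\En_{S\cup S'}(\mathbf 1_S)\ge s/R$.
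\end{proof}

\begin{proposition}\label{p.boot}
There are $\ep,a,R$ depending only on $d$, with $e^{-a/R}\le\frac14$, such that the conclusions of Proposition~\ref{p.add} make every single pair $\{0,v\}$ $R$-good.
\end{proposition}
\begin{proof}
Let $\beta:=16$, $q:=\beta^4$ and $L:=\beta^5$. Routing along nearest-neighbor steps shows that every bundle with $|v|_\infty\le L^{12}$ is $R_0$-good, where $R_0=256(dL^{12})^2$. Set
\[
R_1:=512R_0,\qquad R_2:=512L^dR_1,\qquad R_3:=512q^dR_2 .
\]
We prove the following two statements by induction.
\begin{itemize}
\item[$(\mathsf U_n)$] $(S,v)$ is $R_1$-good if $S$ lies in a coset of $L^n\Z^d$ and $|v|_\infty\le L^n$.
\item[$(\mathsf V_j)$] $(S,v)$ is $R_2$-good if $S$ lies in a coset of $q^j\Z^d$ and $|v|_\infty\le L^j$.
\end{itemize}
Both hold up to index $12$. Only finitely many values of the parameters in Lemma~\ref{l.route} will occur, so $\ep$ and $a$ can be fixed in advance.

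\step1 We show that $(\mathsf V_j)$ for all $j\le n$ implies $(\mathsf U_n)$. Let $X_i:=q^i\{0,\dots,\beta^i-1\}^d$. We claim that $(S+X_i,v)$ is $R_3$-good for $12\le i\le n$. For $i=n$ this follows from $(\mathsf V_n)$.

For $i<n$, write $z\in X_i$ as $q^i(qz'+z'')$ with $z''\in\{0,\dots,q-1\}^d$. Give $z$ the $\beta^d$ children
\[
q^{i+1}\big(z'+q^{-1}\beta^i(z''+qm)\big),\qquad m\in\{0,\dots,\beta-1\}^d .
\]
Each point of $X_{i+1}$ is a child exactly once, and the displacement depends only on $(z'',m)$. Route each pair by moving to a child, moving by $v$, and moving back. The short steps form $2L^d$ bundles covered by $(\mathsf V_{i+1})$. With all weights equal to $2$, the claim for $i$ follows from the claim for $i+1$, because $128\beta^{-d}(2L^dR_2+R_3)\le R_3$.

Finally, route $(S,v)$ through $(S+X_{12},v)$ in the same way. This gives $(\mathsf U_n)$, because $128(2R_0+\beta^{-12d}R_3)\le R_1$.

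\step2 Let $j\ge12$ and $n:=\lceil4(j+1)/5\rceil\le j$. We show that $(\mathsf U_n)$ and $(\mathsf V_j)$ imply $(\mathsf V_{j+1})$. Write $v=v_1+\dots+v_L$ with $|v_i|_\infty\le L^j$. For each $z\in q^j\{0,\dots,q-1\}^d$, route $x$ to $x+v$ by the steps $z,v_1,\dots,v_L,-z$.

The steps $v_i$ form $L$ bundles covered by $(\mathsf V_j)$, and we give them weight $L$. After splitting $S$ into cosets of $L^n\Z^d$, the steps $\pm z$ form at most $2q^dL^d$ bundles covered by $(\mathsf U_n)$. We give them weight $2$. It remains to check that
\[
64\big(4L^dR_1+L^2q^{-d}R_2\big)\le R_2 .
\]
This holds because $64L^2q^{-d}\le\frac14$ when $d\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Fix $E$ small and $\eta>0$. By Proposition~\ref{p.boot}, $\En_{\{0,v\}}(\mathbf 1_0)\ge1/R$ with probability at least $\frac34$. As $v\to\infty$, we have $P_v\to0$ strongly, so this energy converges to the ground conductance $c_0$ of the network with $A=\{0\}$. For that network $N=F(1-iF)^{-1}$, where $F:=P_0^{1/2}Q(\bH-i\eta)^{-1}Q^*P_0^{1/2}$. Hence
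\[
\cc\,c_0=\Tr(\Im N-NN^*)=\Tr\big((1-iF)^{-1}(\Im F)((1-iF)^{-1})^*\big)\le\Tr\Im F .
\]
So $\P[\Tr\Im F\ge\cc/R]\ge\frac34$ for all small $\eta$.

For almost every $E$, all entries of the resolvent almost surely have finite limits as $\eta\downarrow0$. These limits are real on finite clusters. Thus, with positive probability, some $x\in\C_\infty$ has $\Im(H-E-i0)^{-1}(x,x)>0$. This event is translation invariant, so it has probability one. Fubini's theorem concludes the proof, since this imaginary part is $\pi$ times the density of the spectral measure of $\delta_x$.
\end{proof}

\section{The coarse-grained operator}\label{s.cg}

\subsection{Regularity of the cluster}
We use the following facts about supercritical percolation. Each concerns only the edges within a bounded number of blocks. The gradient $\nabla$ is taken along open edges.
\begin{enumerate}
\item[(C1)] Near a given block there is exactly one cluster $\C$ of microscopic diameter at least $r^{1/2}$. Every microscopic cube of side $r^{1/2}$ in the core contains at least $cr^{d/2}$ anchors with open leaves.
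\item[(C2)] $\|u\|_{\ell^2(\C\cap\square_z)}\le Cr\|\nabla u\|_{\ell^2(3\square_z)}+C|Qu(z)|$.
\item[(C3)] The other clusters have microscopic diameter $\prec1$. The graph distance between $x,y\in\C$ is $\prec1+|x-y|$.
\item[(C4)] Let $\square$ be a cube of microscopic side comparable to $r$. If $\bH u=F$ on $\C\cap2\square$, then for distinct $x,y\in\C\cap\square$,
\[
|u(x)|+r\frac{|u(x)-u(y)|}{|x-y|}\prec\lambda\|u\|_{\ell^2(2\square)}+\|F\|_{\infty}.
\]
\end{enumerate}
Properties (C1) and (C2) hold with probability at least $1-e^{-r^c}$, and we then call the block \emph{regular}. Properties (C1) and (C3) follow from~\cite{PP,AP} and independence at a distance. Property (C2) follows from (C1) and the Poincar\'e inequality of~\cite{Ba}.

For (C4), we use~\cite[Theorem 2(iii)]{AD}. It provides a random radius $\mathcal X$ with a stretched exponential tail such that harmonic functions on $\C_\infty\cap B_R$ satisfy
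\[
\|\nabla u\|_{\underline L^2(B_s)}\le C\|\nabla u\|_{\underline L^2(B_R)}\qquad(\mathcal X\le s\le R),
\]
where the norms are normalized by volume. A bounded right side is handled by summing Dirichlet corrections over dyadic balls. The term $r^2Eu$ is absorbed by interpolation.

Changing one or two edges alters the law by a bounded density, so all four properties survive such changes. In particular, pieces of $\C$ cut off by one or two edges have microscopic diameter $\prec1$. The small clusters decouple, $Q$ does not see them, and $\bH$ has a bounded inverse on them. We ignore them from now on.

\subsection{The Schur complement}
Let $\Omega$ be a union of regular blocks with regular neighbors. Let $\mathcal X_\Omega$ be the space of functions supported in $\C\cap\Omega$ with $Qu=0$. By (C2), for $\kappa$ small,
\[
\langle u,\bH u\rangle\ge c\big(r^2\|\nabla u\|^2+\|u\|^2\big)\qquad(u\in\mathcal X_\Omega).
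\]
Let $\bR$ be the inverse of $\bH$ on $\mathcal X_\Omega$. Let $\Psi U$ minimize $\langle u,\bH u\rangle$ among functions supported in $\Omega$ with $Qu=U$. Put $K_\Omega:=\Psi^*\bH\Psi$, so that $\bH\Psi=Q^*K_\Omega$ in $\Omega$. Every solution of $\bH u=f+Q^*F$ in $\Omega$ satisfies
\begin{equation}\label{e.rep}
u=\Psi Qu+\bR f+\mathcal Bu\quad\text{in }\Omega,
\end{equation}
where $\mathcal Bu$ depends only on the values of $u$ on the outer boundary of $\Omega$.

Conjugation by slowly varying exponentials preserves coercivity. Hence $K_\Omega$, $\Psi$, $\bR$, $r\nabla\Psi$ and $r\nabla\bR$ are bounded, and their block norms decay exponentially. The same decay holds for $\mathcal B$, with a polynomial prefactor. By (C4), for $x,x'\in\C$ in the core of $\square_z$ at microscopic distance at most $s$,
\begin{equation}\label{e.samp}
|\Psi U(x)-\Psi U(x')|\prec\frac sr\,\lambda\sum_ye^{-c|y-z|}|U(y)| .
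\end{equation}

For $|x-y|\le\rho$, define $K(x,y):=K_\Omega(x,y)$, where $\Omega$ is the cube of radius $10\rho$ around the rounded midpoint of $x$ and $y$. Set $K(x,y):=0$ if $|x-y|>\rho$, or if $\Omega$ or a neighboring block is not regular. Then $K$ is stationary, symmetric, bounded and finitely dependent. For any regular $\Omega$, it agrees with $K_\Omega$ up to negligible errors at distance $\rho$ from $\partial\Omega$. Let $\bar K:=\E K$, and write $\bar K(p)$ for its Fourier symbol.

\begin{lemma}\label{l.K}
\emph{(i)} Flipping one edge changes the entries of $K$ by $\prec\lambda^2$.

\emph{(ii)} Closing the leaf of an anchor $x$ raises $K_\Omega$ by $t_x\psi_x\psi_x^T$. Here $t_x\asymp1$ and $\psi_x(y):=\Psi e_y(x)$. Moreover $\lambda\sum_{x\in\square_z}\psi_x=e_z$.

\emph{(iii)} As $r\to\infty$, $\bar K(p)$ converges with all derivatives on $[-\pi,\pi]^d$ to $(\bar a|p|^2-\kappa^2)m(p)$, with $\bar a>0$ and $m>0$.
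\end{lemma}
\begin{proof}
For (i), use $\Psi U$ as a competitor after the flip. Extend it by a constant to a newly attached piece, or restrict it if a piece is cut off. By (C3) and (C4), the energy increases by $\prec\lambda^2\|U\|^2$, and the constraint is violated by $\prec\lambda^2\|U\|$. This bounds the new form from above. Exchange the two configurations and polarize.

For (ii), eliminating an open leaf produces the potential $-r^2E/(1-E)$ at $x$. This is a rank-one perturbation of norm $O(\kappa^2)$. The last identity is $Q\Psi=1$.

For (iii), fix a cube $\Omega$. By qualitative homogenization~\cite{AD,Fa}, $K_\Omega$ converges in probability to the corresponding matrix for a multiple of $-\bar a\Delta-\kappa^2$, constrained by averages over the cores. Uniform exponential decay gives convergence of the symbols in a complex strip. The reciprocal of the limit is a positive multiple of
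\[
\sum_{n\in\Z^d}\frac{g(p+2\pi n)}{\bar a|p+2\pi n|^2-\kappa^2},\qquad g(p):=\prod_j\Big(\frac{\sin(p_j/4)}{p_j/4}\Big)^2 .
\]
The terms with $n\ne0$ are nonnegative and have a bounded sum. The stated form follows for small $\kappa$.
\end{proof}

So $\mathfrak S:=\{\bar K=0\}$ is a smooth, strictly convex hypersurface close to a small sphere, and $\nabla\bar K\neq0$ on it.

\subsection{Partial resampling}
Given $\chi:\Z^d\to[0,1]$, we generate the percolation configuration from a sample $h$ by resampling each edge of $\square_z$ with probability $\chi(z)^2$. Let $\xi$ denote the resampling variables, and set
\[
V:=K-\E_\xi K,\qquad \Sc[Y]:=\E_\xi[VYV].
\]
When $\chi\equiv1$ we write $\Sc^0$. With $e_p(x):=e^{ip\cdot x}$, define $\sigma\ge0$ by $\Sc^0[e_qe_q^*]e_p=\sigma(p,q)e_p$.

We use the moment inequality of~\cite{BBLM}. If $F$ is a function of independent variables and $F^{(i)}$ is obtained by resampling the $i$th one, then
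\begin{equation}\label{e.ES}
\|F-\E F\|_q\le C\sqrt q\,\Big\|\Big(\sum_i|F-F^{(i)}|^2\Big)^{1/2}\Big\|_q\qquad(q\ge2).
\end{equation}

\begin{lemma}\label{l.V}
Let $\chi_a$ be the maximum of $\chi$ within distance $20\rho$ of $a$. Up to negligible errors, the following hold.
\begin{enumerate}
\item[(i)] $|V(a,b)|\prec\chi_a\lambda+\lambda^2$ and $\E_\xi|V(a,b)|^2\prec\chi_a^2\lambda^2$.
\item[(ii)] If $Y\ge0$ is polynomially bounded and independent of $\xi$, then
\[
\lambda^2\sum_z\chi(z)^2Y(z,z)^2\prec\Tr(Y\Sc[Y]).
\]
\item[(iii)] $\sigma\prec\lambda^2$, and $\sigma(p,q)\ge c\lambda^2$ for $p,q$ in a neighborhood of $\mathfrak S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number of resampled edges near $a$ is $\prec1+\chi_a^2\lambda^{-2}$, with mean $\prec\chi_a^2\lambda^{-2}$. So (i) follows from Lemma~\ref{l.K}(i) and~\eqref{e.ES}.

For (ii), note that $\Tr(Y\Sc[Y])=\E_\xi\|Y^{1/2}VY^{1/2}\|_{\rm HS}^2$. Condition on all edges other than leaves, and keep only the first-order terms of the orthogonal expansion in the leaves. This gives the lower bound
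\[
c\,\E_\xi\sum_x\chi^2\|Y^{1/2}A_xY^{1/2}\|^2_{\rm HS},
\]
where $A_x$ is the conditional mean of $t_x\psi_x\psi_x^T$. Up to a negligible error, $A_x$ has rank $\prec1$, so $(\Tr YA_x)^2\prec\|Y^{1/2}A_xY^{1/2}\|^2_{\rm HS}$. By Lemma~\ref{l.K}(ii) and Cauchy--Schwarz, $\sum_{x\in\square_z}\Tr YA_x\ge cY(z,z)$. A block has at most $\lambda^{-2}$ anchors, and (ii) follows.

The upper bound in (iii) follows from (i). The same expansion in the leaves gives
\[
\sigma(p,q)\ge c\lambda^2\Big|\E\sum_{x\in\square_0}t_x\overline{\Psi e_p(x)}\,\Psi e_q(x)\Big|^2 .
\]
Near $\mathfrak S$ we have $\bar K(p)=O(\kappa^2)$, so the mean of $r^2\|\nabla\Psi e_p\|^2$ over a block is $O(\kappa^2)$. By (C2), on $\square_0$ the function $\Psi e_p$ is within $O(\kappa)$ in mean square of a positive constant of order $\lambda$. The real part of the expectation above is therefore at least $c-C\kappa$.
\end{proof}

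\section{Absence of resonances}\label{s.res}

The medium outside a cell could trap waves at its boundary. We show that it rarely does, whatever that medium is.

\begin{proposition}\label{p.res}
Let $m\ge1$ and let $\Gamma$ be admissible with $\Gamma_s=\theta$ on $\square_z$. Conditionally on the edges at distance more than $\LL^C$ from $z$,
\[
\E\big[\theta\Tr(\mathbf 1_{\square_z}\Im(\bH-i\Gamma)^{-1})\big]\le\LL^{-m}.
\]
\end{proposition}
\begin{proof}
We work in a cube of radius $\LL^C$ around $z$. Except on an event of negligible probability, (C1)--(C4) hold there. Put $\theta_0:=e^{-\LL^2}$.

\step1 \emph{Tails.} Let $n:=\lceil C_1\log\LL\rceil$. A \emph{tail} is based at a vertex $x\in\C$ in a core whose coordinates are all $2\bmod4$. It consists of the open path $x,x+e_1,\dots,x+ne_1$ and the $n$ edges from $x+je_1$ to $x+je_1+e_2$. The states $\mathsf b\in\{0,1\}^n$ of these $n$ edges are arbitrary. All other edges at the $2n$ new vertices are closed. The bits $\mathsf b$ do not affect $Q$.

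Eliminating the tail leaves a potential $r^2m_{\mathsf b}(E)$ at $x$, up to an error $\mathrm{poly}\cdot\theta$. The function $m_{\mathsf b}$ is a continued fraction whose $j$th level contains $\mathsf b_jE/(1-E)$. Its expansion at $E=\infty$ recovers the bits one by one. So the $m_{\mathsf b}$ are distinct quotients of integer polynomials of degree at most $2n$, with coefficients at most $C^n$. Consequently $|m_{\mathsf b}(E)-m_{\mathsf b'}(E)|\ge E^{Cn}\gg\theta_0$ for $\mathsf b\ne\mathsf b'$.

Divide the cores into cubes of microscopic side $r\LL^{-C}$. Except with probability $e^{-r^c}$, each contains the base of a tail. Choose one in each cube, without looking at the bits. Add the absorber $\theta_0$ at the chosen bases, and call the new resolvent $\bG$.

For a base $x$ we have $\theta_0\Im\bG(x,x)\le\min\{1,\theta_0/|r^2m_{\mathsf b}-\zeta|\}$, up to the error above, with $\zeta$ independent of $\mathsf b$. At most one $\mathsf b$ makes this larger than $\theta_0^{1/2}$. Hence its mean is at most $\max\{\pp,1-\pp\}^n+\theta_0^{1/2}$. The number of bases is $\prec1$, with an exponent independent of $C_1$. For $C_1$ large, their total contribution to $\nn$ has mean at most $\frac12\LL^{-m}$.

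By Lemma~\ref{l.abs}(i), it now suffices to show that
\begin{equation}\label{e.goal}
\P\big[\|\mathbf 1_{\square_z}\bG\mathbf 1_{\square_z}\|\ge\theta_0^{-2}\big]\le Ce^{-\LL^2}.
\end{equation}

\step2 \emph{A representation of solutions.} Define $\tilde Q$ like $Q$, but replace the value at each anchor by the value at the base in the same small cube. By~\eqref{e.samp}, $\tilde Q\Psi$ is close to the identity, so it has an exponentially decaying inverse. We include the tiny absorbers acting on vertices in the definitions of $\Psi$, $\bR$ and $\mathcal B$. Then~\eqref{e.rep} shows that $u=\bG f$ satisfies, in any cube $\Omega$,
\begin{equation}\label{e.rep2}
u=\tilde\bR f+\Psi(\tilde Q\Psi)^{-1}\tilde Qu+\tilde{\mathcal B}u .
\end{equation}
Here $\tilde\bR:=(1-\Psi(\tilde Q\Psi)^{-1}\tilde Q)\bR$, and $\tilde{\mathcal B}$ is defined likewise. The operator $\tilde{\mathcal B}$ is negligible at distance $\rho$ from $\partial\Omega$.

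\step3 \emph{Resonant spaces.} Let $U_j$ be the cube of radius $4j\rho$ around $z$. Let $X_j$ be the number of singular values of $\mathbf 1_{U_j}\bG\mathbf 1_{U_j}$ that are at least $\theta_0^{-2}$. Let $\Pi_j$ be the $X_j$-dimensional space of functions $u=\bG s$, with $s$ in the span of the corresponding singular vectors. Write $\delta$ for any quantity of size $\mathrm{poly}\cdot\theta_0^{1/2}$. By~\eqref{e.ward},
\begin{equation}\label{e.small}
\|s\|+\|\tilde Qu\|\le\delta\|u\|_{U_j}\qquad(u\in\Pi_j).
\end{equation}

Let $U'$ be the cube halfway between $U_j$ and $U_{j+1}$. Let $\mathcal F$ be the set of edges $e=\{x,y\}$, open or closed, within microscopic distance $r/10$ of $\partial U'$, such that $x,y\in\C$ are connected without using $e$. Put $f_e:=r(\delta_x-\delta_y)$. We claim that
\begin{equation}\label{e.obs}
\|u\|_{U_j}^2\le\mathrm{poly}\sum_{e\in\mathcal F}|\langle f_e,u\rangle|^2\qquad(u\in\Pi_j).
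\end{equation}
Indeed, with overwhelming probability some vertex near $\partial U'$ has all its edges in $\mathcal F$. The equation at that vertex bounds the value of $u$ there. The bound propagates along edges of $\mathcal F$, and then into the dangling pieces, which are too small to resonate. This controls $u$ on $\partial U'$. Now apply~\eqref{e.rep2} in $U'$, together with~\eqref{e.small}.

So the sum in~\eqref{e.obs} is a squared norm on $\Pi_j$. Let $\pi_e$ be the squared norm of the functional $\langle f_e,\cdot\rangle$ on this space. Then $\sum_e\pi_e=X_j$. The edges with $\pi_e\ge r^{-10d}$ carry at least half of this sum.

\step4 \emph{Flipping an edge.} Fix such an edge $e$, and mark with a prime the objects defined after flipping it. Then $\bH'=\bH+tf_ef_e^T$ with $t=\pm1$, while $\C$, $Q$ and the tails are unchanged. Divide all edges into $\prec1$ classes, each so sparse that flipping one edge does not affect whether another edge of its class is in $\mathcal F$. This is possible by (C3). Define
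\[
|\!|\!|v|\!|\!|^2:=\sum_{e'\in\mathcal F'\text{ in the class of }e}|\langle f_{e'},v\rangle|^2+r^{-C}\|v\|^2_{U_j}.
\]
Take $\Omega$ to be $U_{j+1}$ without its outer layer of blocks, and put $\mathcal W:=\tilde{\mathcal B}'\Pi_{j+1}'$. Then $\dim\mathcal W\le X'_{j+1}$.

If $f$ is supported in $U_{j+1}$, then on $U_{j+1}$ the function $\bG'f$ is an element of $\Pi'_{j+1}$ plus a function of norm at most $\theta_0^{-2}\|f\|$. The operator $\tilde{\mathcal B}'$ makes the second part negligible near $U'$. So by~\eqref{e.rep2} and~\eqref{e.small}, the space $\Pi_j'$ is approximated, with relative error $\delta$, by a subspace $\mathcal W_0\subset\mathcal W$ of dimension $X_j'$.

Choose $u=\bG s\in\Pi_j$ with $\langle f_e,u\rangle=1$ and with norm $\pi_e^{-1/2}$ in the sense of Step 3. Then $u=\bG'(s+tf_e)$. For $u'=\bG's'\in\Pi_j'$, the symmetry of $\bG'$ gives $(s+tf_e)^Tu'=s'^Tu$. By~\eqref{e.small} and~\eqref{e.obs}, the functional $\langle f_e,\cdot\rangle$ therefore has norm at most $\delta$ on $\mathcal W_0$.

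On the other hand, $v:=u-t\tilde\bR'f_e$ lies within $\delta$ of $\mathcal W$. By (C3), $\langle f_e,\bR f_e\rangle\prec1$, and the same holds for $\bR'$. Since $e$ is far from the cores, (C4) gives $\|\tilde Q\bR'f_e\|\prec1$. It follows that $|\!|\!|v|\!|\!|\prec\pi_e^{-1/2}$ and
\[
\langle f_e,v\rangle=1-t\langle f_e,\bR'f_e\rangle+O(\lambda\LL^C).
\]
The main term equals $(1+t\langle f_e,\bR f_e\rangle)^{-1}$, and it is at least $\LL^{-C}$ in modulus for either sign of $t$. Hence the squared norm of $\langle f_e,\cdot\rangle$ on the orthogonal complement of $\mathcal W_0$ in $\mathcal W$ is at least $\LL^{-C}\pi_e$.

\step5 \emph{Conclusion.} For a fixed configuration, the sum of these squared norms over a class is at most the dimension $X'_{j+1}-X'_j$ of the complement. A flip changes the law by a bounded density. Summing over $e$ and taking expectations, we obtain
\[
\E X_j\le\LL^C\,\E[X_{j+1}-X_j]+\text{negligible}.
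\]
Since $X_j\le\mathrm{poly}$, iterating $\LL^{C+4}$ times yields~\eqref{e.goal}.
\end{proof}

\subsection*{Cells}
Let $T$ be a power of $\LL$. The \emph{cell of size $T$} around a probe $x$ is defined as follows. Let $D_0$ be the cube of radius $T\ell$ centered at the probe, and set
\[
w:=e^{-\dist(\cdot,D_0)/\ell},\qquad D_1:=\{w^2\ge\lambda^{9/8}\},\qquad\chi:=w^2\mathbf 1_{D_1},\qquad t:=\lambda^{-2/3}.
\]
Let $D_2$ be the $3t$-neighborhood of $D_1$. The absorber $\Theta_x$ has two parts. It equals $\theta_1:=\lambda^{9/8}/t$ on the sites of the \emph{shell} $D_2\setminus D_1$. It equals $\theta$ on all vertices of the blocks outside $D_2$ and within distance $100\rho$ of it.

\begin{proposition}\label{p.shell}
For every $m$, conditionally on the edges at distance more than $\LL^C$ from the shell, $\E\,\nn(\Theta_x)\le k\LL^{-m}$. This holds in the presence of the probes and of the absorbers of other, disjoint cells.
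\end{proposition}
\begin{proof}
By Lemma~\ref{l.abs}(i), we may also add the absorber $\theta$ on a layer of width $100\rho$ along the inner side of the shell. The two layers contain $\prec k$ blocks, which are covered by Proposition~\ref{p.res}. The shell contains $\prec kt$ sites. Writing $G:=Q\bG Q^*$, it thus suffices to prove for each such site $z$ that
\begin{equation}\label{e.weg}
\E[\theta_1\Im G(z,z)]\prec\theta_1/\lambda=\lambda^{1/8}/t .
\end{equation}

Condition on everything except the leaves $\mathsf b$ within distance $\rho$ of $z$. Eliminate $\mathcal X_\Omega$, where $\Omega$ is the $50\rho$-neighborhood of the shell. The remaining operator depends on $\mathsf b$ through a matrix $X(\mathsf b)$ supported within $3\rho$ of $z$. The error is negligible, and it acts only where the absorber is at least $c\theta$. Let $\vartheta(X)$ be the continuous branch of the argument of the perturbation determinant of $X$. Its derivative in a direction $X'$ is $\Tr(X'\Im G)$. So $\vartheta$ is monotone, and its oscillation is at most $\pi$ times the rank, which is $\prec1$. Since $g:=G(z,z)$ satisfies $|g|\le1/\theta_1$,
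\[
\vartheta(X+\theta_1e_ze_z^T)-\vartheta(X)=\int_0^{\theta_1}\frac{\Im g}{|1+sg|^2}\,ds\ge\frac14\theta_1\Im g .
\]

Obtain $\mathsf b^-$ from $\mathsf b$ by closing each leaf independently with probability $\alpha:=C\theta_1$. Note that $\alpha\lambda^{-2}$ is a positive power of $r$. So, with overwhelming probability, in each microscopic cube of side $r\LL^{-C}$ in a core, the proportion of anchors that lose their leaf is comparable to $\alpha$. Let $u:=\Psi U$ be computed for $\mathsf b^-$. Using $u$ as a competitor for $\mathsf b$ gives
\[
\langle U,(X(\mathsf b^-)-X(\mathsf b))U\rangle\ge c\sum_{\text{removed }x}|u(x)|^2 ,
\]
up to a negligible error. By~\eqref{e.samp}, the block $\square_y$ contributes at least
\[
c\alpha|U(y)|^2-o(\alpha)\sum_{y'}e^{-c|y'-y|}|U(y')|^2 .
\]
Sum these bounds with weights $e^{-c|y-z|/2}$. We find $X(\mathsf b^-)\ge X(\mathsf b)+\theta_1e_ze_z^T$, again up to a negligible error. The laws of $\mathsf b$ and $\mathsf b^-$ differ by $\prec\alpha/\lambda$ in total variation. Therefore
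\[
\E[\theta_1\Im g]\le4\,\E[\vartheta(X(\mathsf b^-))-\vartheta(X(\mathsf b))]+o(\theta_1)\prec\theta_1/\lambda .\qedhere
\]
\end{proof}

\section{The averaged medium}\label{s.free}

\begin{lemma}\label{l.Lam}
Let $\lambda^2\le\mu\le\lambda$ and $\Lambda:=(\bar K^2+\mu^2)^{-1/4}$. Then $\|\Lambda\|_{\ell^2\to\ell^4}^2\le C\LL$. For a slab $S$ of width $t$ normal to $e_j$, we have $\|\Lambda(\partial_j\bar K)\mathbf 1_S\|^2\le Ct\LL$. For a set $D$ of polynomial size,
\[
\|\Lambda\mathbf 1_D(K-\bar K)\mathbf 1_D\Lambda\|\prec\lambda\mu^{-1/2}.
\]
\end{lemma}
\begin{proof}
The level sets of $\bar K$ near $\mathfrak S$ have nonvanishing curvature. By the Tomas--Stein theorem~\cite{St}, the spectral density of $\bar K$ near zero is bounded from $\ell^{4/3}$ to $\ell^4$ when $d\ge3$. Integrating against $(s^2+\mu^2)^{-1/2}$ gives the first bound. The second follows from $\int(\partial_j\bar K)^2(\bar K^2+\mu^2)^{-1/2}dp_j\le C\LL$.

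For the third, split $K-\bar K$ into $\prec1$ sums of independent local matrices. After conjugation by $\Lambda$, each term has norm $\prec\lambda$, and the matrix variance is $\prec\lambda^2\|\Lambda\|^2$. Apply the matrix Bernstein inequality~\cite{Tr}.
\end{proof}

Let $G^0:=(\bar K-i0)^{-1}$ and $\nu:=\Im G^0(0)\asymp1$. Let $\Sigma^0:=\Sc^0[G^0]$. Its symbol is a trigonometric polynomial of degree $\prec1$ and size $\prec\lambda^2$. The imaginary part $\gamma^0(p)$ of the symbol is the integral of $\sigma(p,\cdot)$ against a smooth positive measure on $\mathfrak S$. So $\gamma^0\ge0$, and $\gamma^0\ge c\lambda^2$ near $\mathfrak S$.

For $0\le\eta_1\prec\lambda^2$ and a sum $P$ of probes in a cube of radius $\prec\ell$, define
\[
M^P:=(\bar K-\Sigma^0-i\eta_1-iP)^{-1}.
\]
Both $\|M^P\|$ and $\|M^Pe_x\|^2$ are at most $C/(\lambda^2+\eta_1)$. By the Combes--Thomas argument, $M^P$ decays exponentially at rate $c\lambda^2$. This decay persists if we add a perturbation of range $\prec1$ and norm at most $c(\lambda^2+\eta_1)$. For $z\neq0$, let $p_z\in\mathfrak S$ be the point with outer normal $z/|z|$.

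\begin{lemma}\label{l.free}
\emph{(i)} For nearby $x,y$, we have $M^P(x,y)=G^0(x-y)+O(\lambda^c)$.

\emph{(ii)} For $1\le|z|\prec\ell$, with a smooth function $a$ satisfying $|a|\asymp1$,
\[
M^0(z)=|z|^{-\frac{d-1}2}\Big(a\big(\tfrac z{|z|}\big)\exp\Big(ip_z\cdot z+i|z|\frac{\Sigma^0(p_z)+i\eta_1}{|\nabla\bar K(p_z)|}\Big)+O\Big(\frac{\LL^C}{|z|}\Big)\Big).
\]

\emph{(iii)} Let $\mathcal Lu:=M^0\Sc^0[u]M^0$, acting on the nearby entries of $u$ with the supremum norm. Then $\|\mathcal L\|\prec1$ and $\|\mathcal L^{d+1}\|\prec\lambda$.
\end{lemma}
\begin{proof}
For (i), shift the Fourier contour to $p-is\nabla\bar K(p)$ with $s=\LL^{-C}$. Near $\mathfrak S$, the imaginary part of $\bar K-\Sigma^0-i\eta_1$ stays negative during the shift. So no pole is crossed, and the reciprocal is $\prec1$ on the new contour. This proves (i) when $P=0$.

In general, smooth $P$ so that its Fourier transform is supported in $|q|\le\lambda^{2-1/d}$. This changes $P$ by $O(\lambda^{2+1/d})$, and the entries of $M^P$ by $O(\lambda^{1/d})$. The Fourier transform then has $L^1$ norm $\prec\lambda^{3/2}$. Expand $M^P=\sum_nM^0(iPM^0)^n$. The terms with $n>\LL$ are bounded by $\mathrm{poly}\cdot(C\gamma)^n$. In each of the others, all momenta differ by much less than $s$, so the same shift applies to all factors at once. The $n$th term is thus at most $\LL^C(\LL^C\lambda^{3/2})^n$.

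For (ii), write the symbol near $\mathfrak S$ as $i\int_0^\infty e^{-is(\bar K-\Sigma^0-i\eta_1)}ds$ and apply stationary phase in $(p,s/|z|)$. The only stationary point has $p=p_z$ and $s=|z|/|\nabla\bar K(p_z)|$. It is nondegenerate by strict convexity. The amplitude $e^{is(\Sigma^0+i\eta_1)}$ has derivatives $\prec1$.

For (iii), the first bound is Cauchy--Schwarz. The operator $\mathcal L$ is a matrix-valued convolution. Its symbol is a combination of $\prec1$ sums $\sum_ze^{-iq\cdot z}M^0(z)M^0(z+j)$ with $|j|\prec1$, and the coefficients are $\prec\lambda^2$. By (ii), the phase has gradient $2p_z-q$. The directions where this is within $s$ of $2\pi\Z^d$ contribute $\prec s^{d-1}\ell$. The others contribute $\prec s^{-2}$ after one summation by parts. Taking $s=\ell^{-1/4}$ gives $\|\mathcal L\|_{\ell^2\to\ell^2}\prec\lambda$. The kernel of $\mathcal L^{d+1}$ is negligible beyond a distance $\prec\ell$. So its $\ell^1$ norm is $\prec\ell^{d/2}\lambda^{d+1}=\lambda$.
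\end{proof}

\begin{lemma}[Liouville estimate]\label{l.liou}
Let $\eta_1=0$, $\tau\ge\lambda^c$, and let $T$ be a large power of $\LL$. Suppose that $Y$ is Hermitian with bounded nearby entries on $B_{T\ell/2}$. Suppose also that $Y=M^0\Sc^0[Y]M^{0*}+O(\tau)$ for nearby entries in $B_{T\ell/4}$. Then there is $\varphi\in\mathbb R$ such that, for nearby entries in $B_{\ell\LL^5}$,
\[
|Y-\varphi\Im G^0|\prec T^{-1/2}+T\tau .
\]
The exponent of $\LL$ is independent of $T$.
\end{lemma}
\begin{proof}
For $p\in\mathfrak S$ put $\phi(y,p):=\gamma^0(p)^{-1}\sum_{y'}\Sc^0[Y](y,y')e^{ip\cdot(y'-y)}$. This function and its $p$-derivative are $\prec1$. By Lemma~\ref{l.free}(ii),
\begin{equation}\label{e.Y}
Y(x,x')=\sum_{z\ne0}|M^0(z)|^2\gamma^0(p_z)\,\phi(x-z,p_z)\,e^{ip_z\cdot(x-x')}+O(\tau).
\end{equation}
Applying $\Sc^0$, we obtain
\[
\phi(x,p)=\sum_{z\ne0}\frac{\sigma(p,p_z)\gamma^0(p_z)}{\gamma^0(p)}|M^0(z)|^2\,\phi(x-z,p_z)+O(\LL^C\tau).
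\]
By the Ward identity and Lemma~\ref{l.free}(i), the same computation applies to $Y=\Im M^0$, for which $\phi=1+O(\lambda^c)$. So the weights sum to $1+O(\lambda^c)$.

Replace the sums by integrals. Then $\phi$ is harmonic, up to $O(\LL^C\tau)$ per step, for a translation-invariant Markov chain on $\mathbb R^d\times\mathfrak S$. At each step the chain picks a new direction, with density at least $\LL^{-C}$ by Lemma~\ref{l.V}(iii). It then travels an exponential distance with mean between $\ell\LL^{-C}$ and $C\ell$.

From any state $(x,p)$, the law after two steps dominates $\LL^{-C}$ times the uniform law on $B_{\ell\LL^{-C}}(x)\times\mathfrak S$. Hence the direction is regenerated after a geometric number of steps, with mean $\prec1$. Moreover, after $n$ steps the position contains an independent sum of about $n\LL^{-C}$ variables uniform on that ball. So for any two starting states in $B_{2\ell\LL^5}\times\mathfrak S$, the laws after $n$ steps differ by $\prec n^{-1/2}$ in total variation.

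Take $n=T/(10\LL^4)$. The chain stays in $B_{T\ell/5}$ except with negligible probability. So $\phi$ oscillates by $\prec T^{-1/2}+T\tau$ on $B_{2\ell\LL^5}\times\mathfrak S$. Insert this into~\eqref{e.Y}.
\end{proof}

\section{Local equilibrium}\label{s.cell}

Fix a cell of size $T$ around $x$, and generate the medium by partial resampling with its profile $\chi$. Let $b^\Theta_A$ be the form obtained after adding $\Theta_x$, and possibly the absorbers of other disjoint cells.

\begin{proposition}[Concentration]\label{p.conc}
Let $m,m'\ge1$. There is a set of \emph{good} $h$, of probability at least $1-e^{-\LL^{m'}}$, which depends only on $h$ within distance $\ell$ of $D_2$ and has the following property. For good $h$, all values of the edges farther away, all $A$ and all $u,v\in[0,1]^A$,
\[
\P_\xi\big[|b_A^\Theta(u,v)-\E_\xi b_A^\Theta(u,v)|>\LL^{-m}\big]\le e^{-\LL^{m'}} .
\]
\end{proposition}
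\begin{proof}
Call $h$ good if, given $h$, the estimates of Section~\ref{s.cg} and Lemma~\ref{l.Lam} hold on $D_2$ except with probability $e^{-\LL^{m''}}$, where $m''$ is much larger than $m'$. By Markov's inequality, most $h$ are good. All quantities below vary by at most $\mathrm{poly}$ with $\xi$, so exceptional events contribute negligibly. Bars denote $\E_\xi$. We add one more absorber $\eta_1\chi$, where $\eta_1/\lambda^2$ lies between two powers of $\LL$. It is removed in Step~5.

\step1 \emph{Reduction.} Eliminate $\mathcal X_{D_2}$. The remaining variables are the sites of $D_2$ and the vertices outside $D_2$. The reduced resolvent is
\[
G=(\mathcal K+V-i\Gamma)^{-1},
\]
where $\mathcal K$ is real symmetric, and $\mathcal K$ and $\Gamma$ do not depend on $\xi$. Away from $\partial D_2$, the rows of $\mathcal K$ are those of $\E_\xi K$. These statements hold up to negligible errors. The errors act only where $\Gamma\ge\theta$, so they do not affect what follows.

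We have $\Gamma\ge\eta_1w^2$ on $D_2$, and $\Gamma\ge w^2/t$ on the shell. Set $\lambda_1:=\lambda^{7/8}$. Since $\chi\ge\lambda^{9/8}$ on $D_1$, Lemma~\ref{l.V} gives
\begin{equation}\label{e.Vw}
|V(a,b)|\prec\lambda_1w(a)w(b),\qquad\E_\xi|V(a,b)|^2\prec\lambda^2w(a)^2w(b)^2 .
\end{equation}
Let $\zeta$ be a smooth product cutoff at scale $t$. It equals $1$ within distance $t$ of $D_1$, and $0$ beyond distance $2t$. Put $\tilde w:=\zeta w$ and $\G:=\tilde wG\tilde w$.

\step2 \emph{A priori estimate.} We claim that
\begin{equation}\label{e.apr}
\|\G e_y\|_{\ell^4}\prec1+\lambda^2/\eta_1 ,
\end{equation}
with an exponent of $\LL$ independent of $\eta_1$. Take $\mu:=\lambda^2\LL^C+\eta_1$. By Lemma~\ref{l.Lam}, the inverse of $\bar K+\mathbf 1_{D_2}(K-\bar K)\mathbf 1_{D_2}-i\mu$ has the form $\Lambda F\Lambda$ with $\|F\|\le2$. Apply this operator to $\tilde wg$, where $g:=G\tilde we_y$. We get
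\[
\|\Lambda^{-1}\G e_y\|\le2\|\Lambda e_y\|+2\|\Lambda[K,\tilde w]g\|+2\|\Lambda\tilde w(\Gamma-\mu)g\| .
\]
Let $I:=\Im\G(y,y)=\|\Gamma^{1/2}g\|^2$. Then $\|wg\|_{D_2}^2\le I/\eta_1$, and $\|wg\|^2\le tI$ on the shell. Recall that $\|\Lambda\|\le\mu^{-1/2}\le\lambda^{-1}$.

The terms coming from $\mu$, the probes, $\eta_1\chi$ and $[K,w]$ are at most $C(\mu I/\eta_1)^{1/2}$. The shell absorber contributes at most $\lambda^{-1}\theta_1^{1/2}\lambda^{9/16}I^{1/2}\le I^{1/2}$. Finally,
\[
[K,\zeta]=-i\sum_j(\partial_j\bar K)(\partial_j\zeta)+O(t^{-2}+\LL^C\lambda t^{-1}),
\]
and this operator is supported in the shell. By the slab estimate, the main term contributes $\prec I^{1/2}$. So does the remainder, since $\lambda^{-1}t^{-3/2}=1$. We conclude that
\[
\|\Lambda^{-1}\G e_y\|\prec1+(\mu/\eta_1)^{1/2}I^{1/2}.
\]
Since $I\prec\|\Lambda^{-1}\G e_y\|$, the claim follows from Lemma~\ref{l.Lam}.

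\step3 \emph{Fluctuations.} Let $\mathsf Y:=GP_AuG^*$ and $\mathcal Y:=\tilde w\mathsf Y\tilde w$. Then $0\le\mathcal Y\le\Im\G$, so the entries of $\mathcal Y$ are $\prec1$. Also $\|\mathcal Y\|\le1/\eta_1$. Hence $\|\mathcal Ye_y\|_{\ell^4}\prec\lambda^{-1/2}$.

Resample $\xi$ in one block $z$, and use the resolvent identity with~\eqref{e.Vw}. The entry $\G(a,b)$ changes by $\prec\lambda_1\max|\G(a,\cdot)|\max|\G(\cdot,b)|$, where the maxima are over sites near $z$. The same holds for $\mathcal Y$, with one factor $\G$ replaced by $\mathcal Y$. By~\eqref{e.ward}, the matrices $N$ and $\eta_1\chi^{1/2}G\chi^{1/2}$ change by $\prec\lambda_1$ in trace norm. Now~\eqref{e.ES} and Cauchy--Schwarz give
\begin{equation}\label{e.fl}
|\G-\bar\G|\prec\lambda_1,\qquad|\mathcal Y-\bar{\mathcal Y}|\prec\lambda^{3/8}
\end{equation}
entrywise. They also show that $\cc\,b_A(u,v)$ and $\nn(\eta_1\chi)$ fluctuate by $\prec\lambda_1\ell^{d/2}\le\lambda k$.

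\step4 \emph{Self-consistent equations.} Fix a site $a$. Let $V'$ be obtained from $V$ by resampling the blocks within $15\rho$ of $a$. Let $V''$ be obtained by independently resampling those within $50\rho$. Put $\Delta:=V-V'$. Row $a$ of $V$ is independent of $V'$, so
\[
\E_\xi(VG)(a,\cdot)=-\E_\xi(VG\Delta G')(a,\cdot).
\]
Near $a$, the rows of $G$, $G'$ and $G''$ are linear combinations of one another. By~\eqref{e.Vw} and~\eqref{e.apr}, the coefficients differ from the identity by $\prec\lambda_1$. Replace $G$ and $G'$ by $G''$, which is independent of $V(a,\cdot)$ and of $\Delta$. Then use $\E[V(a,b)\Delta(a',b')]=\E[V(a,b)V(a',b')]$, and replace $G''$ by $G$ again. The errors are of third order, and $\lambda_1^3=\lambda^{21/8}$. The same argument applies to $V\mathsf Y$, since the first variation of $\mathsf Y$ is $-G\Delta\mathsf Y-\mathsf Y\Delta G^*$.

Set $\Sigma:=\Sc[\bar G]$ and $Y:=\bar{\mathsf Y}$. Together with~\eqref{e.fl}, we obtain
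\[
\E_\xi[VG]=-\Sigma\bar G-\E_\xi[\ee G],\qquad\E_\xi[V\mathsf Y]=-\Sigma Y-\Sc[Y]\bar G^*-\E_\xi[\ee'\mathsf Y+\ee''G^*].
\]
Each error matrix is supported in $\{\zeta=1\}$ and satisfies $\|w^{-1}\ee w^{-1}\|\le\lambda^{2+c}$. Define
\[
M:=(\mathcal K-\Sigma-i\Gamma)^{-1},\qquad W:=P_Au+\Sc[Y].
\]
Then $\bar G=M+M\E_\xi[\ee G]$, and
\[
Y=MWM^*+M\E_\xi[\ee'\mathsf Y+\ee''G^*]+MW\E_\xi[G^*\ee^*]M^* .
\]
Note that $0\le W\le\Gamma+\Im\Sigma\le\LL^C\Gamma$. The first identity and the Ward identity show that the entries of $\tilde wM\tilde w$ are $\prec1$. So $\|\Gamma^{1/2}M\tilde we_y\|\prec1$ and $\|\Gamma^{1/2}M\tilde w\|_{\rm HS}^2\prec\ell^d$, and the same holds for $G$. Consequently, if $F$ is either $\bar G-M$ or $Y-MWM^*$, then
\begin{equation}\label{e.err}
|(\tilde wF\tilde w)(a,b)|\le\lambda^c,\qquad|\Tr(UF)|\le\lambda^ck\quad\text{for }0\le U\le\LL^C\Gamma .
\end{equation}

\step5 \emph{Removal of $\eta_1\chi$.} Let $\eta_1\le\lambda^2$. In this step the exponents of $\LL$ do not depend on $\eta_1$. By~\eqref{e.apr}, $\|w^{-1}\Sigma w^{-1}\|\le\mu':=\LL^C\lambda^4/\eta_1$. Let $M^+$ be $M$ with the additional absorber $\mu'\chi$. Step~2 applies to $M^+$, with $\mu'$ in place of both $\mu$ and $\eta_1$, and with $\E_\xi K$ in place of $K$. It shows that the entries of $\tilde wM^+\tilde w$ are $\prec1$. By Lemma~\ref{l.abs}(i),
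\[
\Tr(\Im\Sigma\,\Im M)\le\Tr\big((\Im\Sigma+\mu'\chi)\Im M^+\big)\prec\mu'\ell^d .
\]
We have $\Im\Sigma=\Sc[\Im\bar G]$. So~\eqref{e.err} and Lemma~\ref{l.V}(ii) give
\[
\sum_z\chi(z)^2(\Im\bar G(z,z))^2\prec\ell^d\lambda^2/\eta_1 .
\]
By Cauchy--Schwarz,
\begin{equation}\label{e.dos}
\E_\xi\,\nn(\eta_1\chi)\prec k\,(\eta_1/\lambda^2)^{1/2}.
\end{equation}
Choose $\eta_1/\lambda^2$ to be a large negative power of $\LL$. The proposition follows from Step~3 and Lemma~\ref{l.abs}(ii).
\end{proof}

We now show that a probe with zero current has almost no effect on the others. Let $\E_x$ denote the average over the edges within distance $2T_0\ell$ of the probe $x$.

\begin{proposition}[Local equilibrium]\label{p.eq}
Let $T_0$ be a sufficiently large power of $\LL$, and let $\gamma:=T_0^{-2}$. For all $A\ni x$, all $u,v\in[0,1]^A$ and all values of the other edges,
\begin{align}
&\big|\E_x[b_A(u,v)-b_{A\setminus x}(u,v)]\big|\le C\min\{1,\E_x|J_x(u)|\}+\LL^{-1},\label{e.rem}\\
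&\E_x\En_A(u)\ge\E_x\En_{A\setminus x}(u)-\LL^{-1}.\label{e.easy}
\end{align}
Moreover, if $y\in A$ is a neighbor of $x$, then
\begin{equation}\label{e.cur}
\big|\E_x[J_x(u)-J_y(u)]-(u_x-u_y)\big|\le\LL^{-1}.
\end{equation}
\end{proposition}
\begin{proof}
Use the cell of size $T=T_0$, with $h$ good and with the absorbers $\Theta_x$ and $\eta_1\chi$. The parameter $\eta_1\le\gamma\lambda^2$ is chosen last. By Proposition~\ref{p.shell}, \eqref{e.dos} and Lemma~\ref{l.abs}(ii), these absorbers change all the forms by less than $\LL^{-2}$ in mean. So we may keep them. The balls $B_R$ are centered at the probe $x$.

\step1 \emph{The mean resolvent in the interior.} We claim that
\begin{equation}\label{e.int}
\bar G=G^0+O(\lambda^c)\quad\text{for nearby entries in }B_{T\ell/2}.
\end{equation}
Let $\mathsf d(R)$ be the largest difference between nearby entries of $\bar G$ and $G^0$ in $B_R$. In $D_0$, away from its boundary, we have $\Sc=\Sc^0$, $\mathcal K=\bar K$ and $\Gamma=\eta_1+P$. Let $\delta$ be the restriction of $\Sigma-\Sigma^0$ to a ball $B$ slightly smaller than $B_R$. Then $\|\delta\|\prec\lambda^2\mathsf d(R)$.

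Suppose that $\|\delta\|\le c(\lambda^2+\eta_1)$. Then $M^\flat:=((M^P)^{-1}-\delta)^{-1}$ decays exponentially. We have
\begin{equation}\label{e.geo}
\mathbf 1_BM-M^\flat\mathbf 1_B=M^\flat\big((M^\flat)^{-1}\mathbf 1_B-\mathbf 1_BM^{-1}\big)M,
\end{equation}
and the middle factor is supported near $\partial B$. So the rows of $M$ and $M^\flat$ agree, up to negligible errors, at distance $\ell\LL^4$ from $\partial B$. Expand $M^\flat$ to second order in $\delta$, and use~\eqref{e.err} and Lemma~\ref{l.free}(i). There $\bar G-G^0$ satisfies
\[
\bar G-G^0=\mathcal L(\bar G-G^0)+O\big(\lambda^c+\LL^C(\gamma+\mathsf d)\mathsf d\big).
\]
Iterate this $d+1$ times and apply Lemma~\ref{l.free}(iii). We find $C_1$, independent of $T$, such that for $\gamma\le\LL^{-C_1}$,
\begin{equation}\label{e.contr}
\mathsf d(R)\le\LL^{-C_1}\quad\Longrightarrow\quad\mathsf d(R-C\ell\LL^4)\le\tfrac14\mathsf d(R)+\lambda^c .
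\end{equation}

We now lower $\eta_1$ gradually. If $\eta_1/\lambda^2$ is a large power of $\LL$, then $\|\delta\|\prec\lambda^2$ by~\eqref{e.apr}. The nearby entries of $M^\flat-M^P$ are then $O(\|\delta\|/\eta_1)$, so the hypothesis of~\eqref{e.contr} holds with $R=\frac9{10}T\ell$. Next, by~\eqref{e.ward},
\[
|\partial_{\eta_1}\bar G(a,b)|\le\eta_1^{-1}\big(\Im\bar G(a,a)\,\Im\bar G(b,b)\big)^{1/2}.
\]
So after each application of~\eqref{e.contr}, we may multiply $\eta_1$ by $1-c\LL^{-C_1}$ and retain the hypothesis. The final value of $\eta_1$ is reached in $O(\LL^{C_1}\log\LL)$ steps. Then $\LL$ further applications give~\eqref{e.int}, provided $T\ge\LL^{C_1+6}$.

\step2 \emph{The intensity in the interior.} By~\eqref{e.err}, \eqref{e.int} and~\eqref{e.geo}, $Y$ satisfies the hypothesis of Lemma~\ref{l.liou} with $\tau\prec\gamma$. Hence
\begin{equation}\label{e.phi}
Y=\varphi\Im G^0+O(\ep')\quad\text{for nearby entries in }B_{\ell\LL^5},\qquad\ep':=\LL^CT^{-1/2}.
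\end{equation}
Since $0\le Y\le\Im\bar G$, we may take $\varphi\in[0,1]$. For $y$ equal or adjacent to $x$, it follows that
\begin{equation}\label{e.J}
\E_\xi J_y(u)=\cc^{-1}\Tr P_y(u_y\Im\bar G-Y)=u_y-\varphi+O(\ep').
\end{equation}
For $T$ large this proves~\eqref{e.cur}.

\step3 \emph{The self-energy does not see the probe.} Use the index $1$ for the system $A\setminus x$ and the index $2$ for $A$. Put $M:=M_1$ and $M':=(M^{-1}-iP_x)^{-1}$. The nearby entries of $\tilde w(M'-M)\tilde w$ are $O(\lambda^c)$. In the interior this follows from~\eqref{e.int}, \eqref{e.geo} and Lemma~\ref{l.free}(i). Elsewhere it follows from $M'-M=iM'P_xM$ and the decay of the rows of $M$ near the probe. Therefore $\delta:=\Sigma_2-\Sigma_1$ satisfies
\[
\delta=\Sc[M_2\delta M']+\ee,\qquad\|w^{-1}\ee w^{-1}\|\le\lambda^{2+c}.
\]
Let $\tilde\Gamma_j:=\Gamma_2+\Im\Sigma_j$ and $s:=\|\tilde\Gamma_2^{-1/2}\delta\,\tilde\Gamma_1^{-1/2}\|$. By Cauchy--Schwarz and the Ward identity,
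\[
|\langle f,\Sc[M_2\delta M']g\rangle|\le s\,\langle f,\Sc[\Im M_2]f\rangle^{1/2}\langle g,\Sc[\Im M']g\rangle^{1/2}.
\]
Up to errors of the size of $\ee$, we have $\Sc[\Im M_2]=\Im\Sigma_2$ and $\Sc[\Im M']=\Im\Sigma_1$. Also $\Im\Sigma_j\le(1-\LL^{-C})\tilde\Gamma_j$. Hence $s\prec\lambda^c$. Inserting this in the last two displays gives $\|w^{-1}\delta w^{-1}\|\prec\lambda^{2+c}$. So~\eqref{e.err} remains true for the second system with $M'$ in place of $M_2$.

\step4 \emph{Comparison of the fluxes.} Write $\approx$ for equality up to $O(\lambda^ck)$. Let $Y$ and $W$ refer to the second system. With $P':=P_{A\setminus x}$, set
\[
X:=\E_\xi[G_1^*P'vG_1],\qquad U:=P'v+\Sc[X].
\]
The complex conjugate of~\eqref{e.err} compares $X$ with $M^*UM$. Since $\Tr(\Sc[X]Y)=\Tr(X\Sc[Y])$,
\begin{align*}
\Tr(P'vY)&=\Tr(UY)-\Tr(XW)+\Tr(XP_Au)\\
&\approx\Tr U(M'WM'^*-MWM^*)+\Tr(XP'u)+u_x\Tr(XP_x).
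\end{align*}
Write $W=\varphi\tilde\Gamma_1+W^\circ$. By the Ward identity,
\[
M'\tilde\Gamma_1M'^*-M\tilde\Gamma_1M^*=\Im M'-\Im M-MP_xM^* .
\]
By Step~3, $\Tr U(\Im M'-\Im M)\approx0$. So the first part of $W$ contributes $\approx-\varphi\Tr(XP_x)$.

By~\eqref{e.phi}, $W^\circ$ has norm $\prec\ep'\lambda^2$ on $B_{\ell\LL^5}$. Substitute $M'-M=iM'P_xM$, and recall that $P_x^{1/2}M$ is negligible outside that ball. We have
\[
\|U^{1/2}M'P_x^{1/2}\|_{\rm HS}^2\le C\cc,\qquad\|P_x^{1/2}M\|_{\rm HS}^2\le C\cc\lambda^{-2},
\]
and $M'^*U^{1/2}$ has norm at most $C/\lambda$ on the ball. The same bounds hold with $M$ and $M'$ exchanged. Hence $W^\circ$ contributes $\prec\ep'\cc$.

Finally, $\Tr(P'uv\Im\bar G_2)\approx\Tr(P'uv\Im\bar G_1)$. Altogether,
\[
\E_\xi[b_A(u,v)-b_{A\setminus x}(u,v)]=v_x\E_\xi J_x(u)-(u_x-\varphi)\frac{\Tr(XP_x)}{\cc}+O(\LL^C\ep').
\]
Since $\Tr(XP_x)\le2\cc$, this and~\eqref{e.J} give~\eqref{e.rem} for $T$ large.

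For~\eqref{e.easy}, replace $u_x$ by the value in $[0,1]$ that minimizes $\E_\xi\En_A$. At that value $\E_\xi J_x=0$, and the last display applies.
\end{proof}

\section{Proof of additivity}\label{s.add}

Call $B\subset\Z^d$ \emph{separated} if the cells of size $10T_0$ around its points are at mutual distance more than $10\ell$. The lattice is a union of $\prec1$ separated sets. For a finite separated set $B$, resample in all its cells independently. Let $\bar b_A:=\E[b_A\mid h]$. Given $h$, the edges averaged by $\E_x$ are fresh for each $x\in B$. So Proposition~\ref{p.eq} holds for $\bar b$.

\begin{lemma}\label{l.ld}
Let $m\ge1$, let $B$ be separated, and let $n\ge\max\{|A|,|B|\}$. With probability at least $1-e^{-\LL^2n}$,
\[
|b_{A'}(u,v)-\bar b_{A'}(u,v)|\le\LL^{-m}n\qquad\text{for all }A'\subset A\text{ and }u,v\in[0,1]^{A'} .
\]
\end{lemma}
\begin{proof}
A net of polynomial mesh has $e^{C\LL n}$ elements. So it suffices to treat fixed $A',u,v$, with failure probability $e^{-\LL^3n}$.

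Let $\Theta:=\sum_{x\in B}\Theta_x$. Condition on the edges far from the shells. By Proposition~\ref{p.shell}, the conditional mean of $\nn(\Theta)$ is at most $k\LL^{-m'}n$ for any $m'$. The number of remaining edges is $\prec nkt\ell\le nk^2\ell^{-2/3}$, because $k\ge\ell^2$. By Lemma~\ref{l.abs}(iii) and the bounded differences inequality, $\nn(\Theta)\le2k\LL^{-m'}n$ except with probability $\exp(-n\ell^{1/2})$. Since $\nn(\Theta)\le\mathrm{poly}\cdot n$ always, Markov's inequality gives a similar bound for $\E[\nn(\Theta)\mid h]$. By Lemma~\ref{l.abs}(ii), we may thus replace $b$ by $F:=b^\Theta_{A'}(u,v)$.

A cell contains $\prec\ell^{d+1}\le k^2$ edges. By bounded differences again, $F$ is subgaussian in the variables $\xi$ of any one cell, with variance proxy $\LL^{C_2}$. Put $\ep_1:=\LL^{-m-1}$ and $s:=\LL^4/\ep_1$. If $h$ is good in that cell, Proposition~\ref{p.conc} and Cauchy--Schwarz give
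\[
\E_\xi e^{\pm s(F-\E_\xi F)}\le e^{s\ep_1}+e^{-\LL^{m'}/2+Cs^2\LL^{C_2}}\le2e^{s\ep_1}
\]
for $m'$ large. If $h$ is not good there, the left side is at most $e^{Cs^2\LL^{C_2}}$.

Goodness is independent between cells. For $m'$ large, at most $ns^{-2}\LL^{-C_2}$ cells are bad, except with probability $e^{-\LL^4n}$. Multiply these bounds along the martingale that reveals the cells one at a time, and apply Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.add}]
\emph{Step 1.} We prove (i) when $B:=A\setminus A'$ is separated. Let $n\ge|A|$ and $\ep_1:=\LL^{-m}$. By Markov's inequality, we may assume that $h$ is such that the event of Lemma~\ref{l.ld} has conditional probability at least $1-e^{-\LL^2n/2}$. Fix $u\in[0,1]^{A'}$. For $A'\subset A''\subset A$, let $\mathsf m(A'')$ be the minimum of $\bar b_{A''}(\tilde u,\tilde u)$ over extensions $\tilde u$ of $u$. By~\eqref{e.easy},
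\[
\mathsf m(A')\le\mathsf m(A)+\LL^{-1}|B| .
\]

For the converse, we remove the points of $B$ one at a time. Let $f$ be the minimizer for $A''$. Then $\E[J_y(f)\mid h]=0$ for all $y\in A''\cap B$. Apply Lemma~\ref{l.ld} with $v$ ranging over indicator functions. This gives
\[
\sum_{y\in A''\cap B}\E\big[|J_y(f)|\,\big|\,h\big]\le C\ep_1n .
\]
As long as $|A''\cap B|\ge\sqrt{\ep_1}\,n$, some $x\in A''\cap B$ thus has $\E[|J_x(f)|\mid h]\le C\sqrt{\ep_1}$. Let $f'$ be the minimizer for $A''\setminus x$, extended by $f_x$. By positivity and~\eqref{e.rem},
\begin{align*}
\mathsf m(A''\setminus x)&\ge2\bar b_{A''\setminus x}(f,f')-\bar b_{A''\setminus x}(f,f)\\
&\ge2\bar b_{A''}(f,f')-\bar b_{A''}(f,f)-C(\sqrt{\ep_1}+\LL^{-1})\\
&=\mathsf m(A'')-C(\sqrt{\ep_1}+\LL^{-1}).
\end{align*}
The last $\sqrt{\ep_1}\,n$ points cost at most $C$ each, by~\eqref{e.rem}. Therefore
\[
|\mathsf m(A')-\mathsf m(A)|\le C\LL^{-1}|B|+C\sqrt{\ep_1}\,n .
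\]
By Lemma~\ref{l.ld}, the same estimate holds for the random forms, uniformly in $u$, with probability at least $1-e^{-\LL^2n/3}$.

\step2 In general, divide $A\setminus A'$ into $\prec1$ separated sets, and remove them successively with $n=|A|$. The total error is at most $C\LL^{-1}|A|+\LL^C\sqrt{\ep_1}|A|$. Taking $m$ large and then $E$ small proves (i).

\step3 We prove (ii). Let $u=\mathbf 1_S$, and let $x'$ be the partner of $x\in S$. Divide $S$ into $\prec1$ separated sets $B$. For each of them,
\[
\sum_{x\in B}(J_x(u)-J_{x'}(u))=b_{S\cup S'}(u,\mathbf 1_B)-b_{S\cup S'}(u,\mathbf 1_{B'}).
\]
By~\eqref{e.cur} and Lemma~\ref{l.ld}, with probability at least $1-e^{-\LL|S|}$, the sum of these quantities over all $B$ is at least $|S|/2$. Finally, $\sum_{x\in S}J_x(u)=\En_{S\cup S'}(u)$, while $-\sum_{x\in S'}J_x(u)\le\En_{S\cup S'}(u)$. Hence $\En_{S\cup S'}(u)\ge|S|/4$.
\end{proof}

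\end{document}
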